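\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\loz}{\mathsf{P}}
\newcommand{\fwd}{\overrightarrow{P}}
\newcommand{\bwd}{\overleftarrow{P}}
\newcommand{\pres}{\mathfrak{p}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ent}{ent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Free-fermions and Gibbs measures of the five-vertex model}
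\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the five-vertex model underlying Grothendieck polynomials has exactly one ergodic Gibbs measure for each slope in its liquid phase, for every corner weight $r>0$.
The proof realizes any such measure as one layer of a three-dimensional free-fermion field.
For $r>1$ we also determine the local statistics under arbitrary boundary conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Grothendieck polynomials were introduced by Lascoux and Sch\"utzenberger~\cite{LS82} to represent Schubert classes in K-theory, and their duals were described combinatorially by Lam and Pylyavskyy~\cite{LP07}.
These functions have two exactly solvable descriptions.
They are matrix elements of half-vertex operators acting on free-fermions~\cite{IMS24}, and they are partition functions of the five-vertex model~\cite{MS13}.
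The dual functions also give the law of last-passage percolation~\cite{MS20,Yel20}.
The five-vertex model is interacting, and Iwao, Motegi, and Scrimshaw~\cite{IMS24} point out that this prevents them from passing between the two descriptions.
We construct such a passage at the level of random configurations and use it to determine the equilibrium states of the model.

The five-vertex model consists of disjoint monotone lattice paths with a weight $r>0$ for each corner.
It was studied by Noh and Kim~\cite{NK94}, and its surface tension and limit shapes were found by de Gier, Kenyon, and Watson~\cite{dGKW21}; see also~\cite{dGKWZ26,KP22}.
The surface tension is strictly convex on the \defn{liquid phase}
\begin{equation}
\label{eq:liquid}
\mcL_r = \{ (s_1,s_2) \mid s_1,s_2>0, \; s_1+s_2<1, \; s_1s_2<r^2(1-s_1)(1-s_2) \},
\end{equation}
which is the whole open triangle when $r\geq1$.
It is conjectured that each slope in $\mcL_r$ carries a unique ergodic Gibbs measure, and that this measure is the limit of the model on a torus~\cite[Sec.~2.1, 2.2]{KP22}.
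At the free-fermion point $r=1$ the model is uniform lozenge tilings, and this is a theorem of Sheffield~\cite{She05}.
Aggarwal~\cite{Agg22}, working with the ferroelectric six-vertex model, treated the slopes \emph{outside} the liquid phase: there is no ergodic Gibbs measure in the coexistence region and exactly one on its boundary.
Gorin and Korotkikh~\cite{GK25} constructed families of five-vertex Gibbs measures in a quadrant.

Our main result (Theorem~\ref{thm:uniqueness}, Corollary~\ref{cor:torus}) proves this conjecture for all $r>0$: for every $s\in\mcL_r$ there is exactly one ergodic Gibbs measure $\mu_s$ of slope $s$, and the torus measures of slope $s$ converge to it.
The essential case is $r<1$.
For $r>1$ the interaction is convex in suitable coordinates, so Sheffield's cluster swapping might also give uniqueness.
For $r<1$ it is not convex, the lattice condition for the FKG inequality fails, and phase separation does occur at other slopes.

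For $r>1$ we prove more (Theorem~\ref{thm:local}, Corollary~\ref{cor:limit_shape}).
In any domain with any boundary condition, the local statistics converge to $\mu_s$ at every point where the limit shape is differentiable with gradient $s\in\mcL_r$.
For $r=1$ this was conjectured by Cohn, Kenyon, and Propp~\cite{CKP01} and proved by Aggarwal~\cite{Agg23}, whose theorem we use.
We do not obtain this pointwise statement for $r<1$, and we do not treat the periodic weights of~\cite{KP22}.

The idea is to take an \emph{arbitrary} five-vertex Gibbs measure and grow further layers above and below it.
We show that the resulting stack is reversible, and reversibility forces its vertical cross-sections to be uniform lozenge tilings.
Those are known to be rigid, and a single cross-section determines the law of the stack.
The growth rule is the block-and-push form of domino shuffling for Schur processes~\cite{BF14,EKLP92,WW09}.
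Gavrilova and Petrov~\cite{GP24} showed earlier that a Grothendieck random partition is a cross-section of a Schur process.
Our entropy argument is in the spirit of the correspondence between cellular automata and Gibbs measures in~\cite{GKLM89}, and the use of log-concavity of heights comes from~\cite{She05}.

Section~\ref{sec:background} recalls the five-vertex model and lozenge tilings.
Section~\ref{sec:stacks} introduces stacks and builds one from free-fermions.
Section~\ref{sec:rigidity} shows that it is the only possible local limit.
Section~\ref{sec:results} contains the uniqueness theorem, and Section~\ref{sec:local} treats arbitrary boundary conditions for $r>1$.

\section{Background}
\label{sec:background}

Points of $\ZZ^2$ are written $p=(i,j)$, and $\one=e_1+e_2$.
We fix $r>0$ and put $t=r^2$.
Since the case $r=1$ is known, we assume $t\neq1$.
A \defn{pattern} of a function is the list of its increments on a fixed finite set.
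Estimates $o(N)$ for random quantities are meant in probability.

\subsection{The five-vertex model}

A \defn{height function} is a map $h\colon\ZZ^2\to\ZZ$ whose increments along $e_1$, $e_2$, and $\one$ lie in $\{0,1\}$.
Its level lines are the paths of the model.
A unit square has five possible patterns, and the two with $h(q+e_1)=h(q+e_2)$ and $h(q+\one)\neq h(q)$ are the \defn{corners}.
A random height function is \defn{Gibbs} if, given its values outside a finite set, its values inside have probability proportional to $r^{\#\text{corners}}$.
In infinite volume we work up to an additive constant and condition on differences.
We say $h$ has \defn{slope} $s$ if almost surely $h(q)=s\cdot q+o(\abs{q})$.
Every ergodic measure has a slope.

It is convenient to view the graph of $h$ from another direction.
Define $L$ by
\begin{equation}
\label{eq:shear}
L(p)\geq x \iff h(p+x\one)\geq x.
\end{equation}
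If $h$ has a slope $s$ in the open triangle, then $L$ is a \defn{surface}, that is, a map $\ZZ^2\to\ZZ$ that is weakly increasing in each variable.
Its slope is $\sigma=s/(1-s_1-s_2)$, and $s\in\mcL_r$ becomes
\begin{equation}
\label{eq:liquid_sigma}
\sigma_1,\sigma_2>0, \qquad\qquad \sigma_1\sigma_2<t(1+\sigma_1)(1+\sigma_2).
\end{equation}
We call such a $\sigma$ \defn{liquid}.
The two kinds of corners are counted by
\[
c_p(L)=L(p+\one)-\max\{L(p+e_1),L(p+e_2)\},
\qquad
\bar c_p(L)=\min\{L(p+e_1),L(p+e_2)\}-L(p).
\]
Their sums $c$ and $\bar c$ over the unit squares of $[0,m]^2$ satisfy
\begin{equation}
\label{eq:corners}
c(L)-\bar c(L)=L(0,0)+L(m,m)-L(m,0)-L(0,m).
\end{equation}
Hence $h$ is Gibbs exactly when $L$ is Gibbs for the weight $t^{c(L)}$, or equivalently $t^{\bar c(L)}$.
Read from right to left, two consecutive rows of $L$ are partitions $\mu\subseteq\lambda$, and they contribute to $c(L)$ the number of nonempty columns of $\lambda/\mu$.
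So the transfer matrix is the dual Grothendieck polynomial $g_{\lambda/\mu}$ evaluated at the single variable $t$.

The points $q$ with $h(q+\one)=h(q)$ are the points $p+L(p)\one$, one for each $p$.
Conditioning on $h(\one)=h(0)$ is therefore a Palm correspondence.
It is a bijection from the translation-invariant Gibbs measures for $h$ of slope $s$ to those for $L$ of slope $\sigma$, and it preserves ergodicity.
The inverse sends a law $Q$, normalized by $L(0)=0$, to the law of the height function of $L+y$ under
\begin{equation}
\label{eq:palm}
\frac{1}{1+\sigma_1+\sigma_2}\, Q(dL)\otimes\bigl(\text{counting measure on } 0\leq y\leq -L(-\one)\bigr).
\end{equation}

\subsection{Lozenge tilings}

For $y,y'\in\ZZ^{\ZZ}$, write $y\prec y'$ if $y_k\leq y'_k\leq y_{k+1}$ for all $k$.
An array with $y(i)\prec y(i+1)$ for all $i$ encodes a lozenge tiling.
It has a \defn{particle} with label $k$ at $(i,y_k(i)+k)$, and its lozenge height function is $H(i,z)=\max\{k\mid y_k(i)+k\leq z\}$.

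For $0<\sigma_1<\kappa$, let $\loz$ be the ergodic Gibbs measure on tilings for which $y_k(i)=\sigma_1i+\kappa k+o(\abs{i}+\abs{k})$.
It is tail trivial, and $\Var_{\loz}(H(v)-H(0))$ is unbounded in $v$~\cite{KOS06,She05}.
Let $\loz^\circ$ be the law of the array when we condition on a particle at the origin and give it the label $0$.
We need the following special case of the main theorem of~\cite{Agg23}.

\begin{thm}[Aggarwal]
\label{thm:aggarwal}
Let $H_N$ be a uniformly random lozenge height function on the regular hexagon of side $N$ centered at the origin, with boundary values within $o(N)$ of an affine function having the slope of $\loz$.
If $v_N=o(N)$, then the tiling near $v_N$ converges in law to $\loz$.
\end{thm}

\subsection{Log-concavity}

Let $V$ be a finite set, and let $\omega\colon\ZZ^V\to[0,\infty)$ satisfy
\[
\omega(f+1)=\omega(f), \qquad\qquad \omega(f)\omega(f')\leq\omega(f\vee f')\omega(f\wedge f').
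\]
Uniform lozenge height functions are an example.
So are five-vertex surfaces when $t>1$, because $\max$ is submodular.
Fix boundary values on a subset of $V$, and let $Z(g)$ be the total weight of the $f$ that equal $g$ on a given set $W\subseteq V$.

\begin{lemma}
\label{lemma:four_functions}
For every integer $n\geq0$,
\begin{equation}
\label{eq:four_functions}
Z(g)Z(g')\leq Z\bigl((g-n)\vee g'\bigr)\, Z\bigl(g\wedge(g'+n)\bigr).
\end{equation}
In particular, for $v\in W$ the law of $f(v)$ is log-concave, with or without conditioning on the pattern on $W$.
If two patterns $\xi,\xi'$ vanish at $v$ and are bounded by $R$, then $f(v)$ given $\xi$ is stochastically dominated by $f(v)+2R$ given $\xi'$.
\end{lemma}

\begin{proof}
Apply the four functions theorem~\cite{AD78} to $f-n$ and $f'$.
Their join has the prescribed boundary values, and so does their meet after adding $n$.
This gives~\eqref{eq:four_functions}.
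Taking $g=\xi+x$ and $g'=\xi+x'$ with $0\leq n\leq x-x'$ gives log-concavity.
Taking $g=\xi+x$, $g'=\xi'+x'$, and $n=x-x'-2R\geq0$ gives the last claim in the likelihood ratio order.
\end{proof}

We say $x$ is \defn{$\epsilon$-central} for a law $\pi$ on $\ZZ$ if $\epsilon\leq\pi[x,\infty)\leq1-\epsilon$.

\begin{lemma}
\label{lemma:log_concave}
Let $\pi_N,\pi'_N$ be log-concave laws on $\ZZ$ with $\max_x\pi_N(x)\to0$ and $\sup_x\abs{\pi_N[x,\infty)-\pi'_N[x,\infty)}\to0$.
Then $\pi'_N(x')/\pi_N(x)\to1$, uniformly for $x$ that are $\epsilon$-central for $\pi_N$ and for bounded $x'-x$.
\end{lemma}

\begin{proof}
Put $\delta=\max\pi_N$.
Comparing the tails with geometric series shows that an $\epsilon$-central $x$ satisfies $\pi_N(x)\geq\epsilon\delta/2$ and $\pi_N(x\pm1)/\pi_N(x)=1+O(\delta/\epsilon)$.
The same holds for $\pi'_N$ and its maximum $\delta'$.
At least a constant times $1/\delta$ points are $\frac18$-central for $\pi'_N$, so $\delta'=O(\delta)$.
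For small $\eta$, both laws are therefore constant up to a factor $1+O(\eta/\epsilon)$ on the interval of length $\eta/\delta$ around $x$.
Its two masses differ by $o(1)$ and are bounded below in terms of $\eta$ and $\epsilon$.
Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Free-fermion stacks}
\label{sec:stacks}

\subsection{The local rule}

A \defn{stack} is an array of integers $y_k(p)$, indexed by \defn{sites} $(k,p)\in\ZZ\times\ZZ^2$, such that $y(p)\prec y(p+e_1)$ and $y(p)\prec y(p+e_2)$.
Each \defn{layer} $y_k$ is a surface, and each \defn{row} $(y_k(i,j))_{k,i}$ is a lozenge tiling.
The \defn{time} of a site is $i+j$.
For given $k$ and $p$, put
\begin{align*}
u&=y_{k+1}(p), & A&=\max\{y_k(p+e_1),y_k(p+e_2)\},\\
w&=y_k(p+\one), & B&=\min\{y_{k+1}(p+e_1),y_{k+1}(p+e_2)\}.
\end{align*}
Given $y(p+e_1)$ and $y(p+e_2)$, interlacing says that $u$ and $w$ lie in $[A,B]$ for every $k$.
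Let $G$ be geometric, with $\PP(G\geq n)=\min(t,1/t)^n$.
The \defn{forward} and \defn{backward rules} are
\begin{equation}
\label{eq:rule}
\begin{aligned}
t<1&: & w&=\min\{u,A+G\}, &\qquad u&=\max\{w,B-G\},\\
t>1&: & w&=\max\{u,B-G\}, &\qquad u&=\min\{w,A+G\}.
\end{aligned}
\end{equation}
They preserve interlacing, are monotone, and commute with adding constants.
The symmetry $y_k(p)\mapsto-y_{-k}(-p)$ exchanges them.
We write $\fwd(w\mid u)$ and $\bwd(u\mid w)$ for their kernels, and we call the five sites that enter a rule the \defn{parents} of the site it produces.
The basic identity is
\begin{equation}
\label{eq:balance}
t^{B-u}\,\fwd(w\mid u)=t^{w-A}\,\bwd(u\mid w).
\end{equation}
Indeed, for $t<1$ both sides vanish unless $w\leq u$, and then they equal $t^{w-A+B-u}$, times $1-t$ if $w\neq u$.
For $t>1$ both vanish unless $u\leq w$, and then they equal $t^{w-u}$, times $1-1/t$ if $w\neq u$.

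Note that $B-u=\bar c_p(y_{k+1})$ and $w-A=c_p(y_k)$.
So~\eqref{eq:balance} moves the five-vertex weight from one layer to the next.
It also expresses the commutation of two half-vertex operators, which is what links the two descriptions.

Let $\mcB_N$ be the box of sites with $\abs{k},\abs{i},\abs{j}\leq N$.

\begin{dfn}
A random stack, possibly taken up to an additive constant, is \defn{reversible} in $\mcB_N$ if the following hold for every time $\tau$.
\begin{itemize}
\item[(F)] Given the values in $\mcB_N$ at times before $\tau$, the values at those sites of time $\tau$ whose forward parents lie in $\mcB_N$ are independent with laws $\fwd$.
\item[(B)] The same holds with later times, backward parents, and $\bwd$.
\end{itemize}
\end{dfn}

Under (F) we may enlarge the probability space so that the stack obeys the forward rule with independent variables $G$, each independent of everything at earlier times.
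We call these variables the \defn{noise}.

\subsection{The canonical stack}

For liquid $\sigma$ and $0<\theta<\pi/(1+\max\sigma_i)$, put
\[
a=\frac{\sin\sigma_1\theta}{\sin(1+\sigma_1)\theta},
\qquad\qquad
b=\frac{\sin\sigma_2\theta}{\sin(1+\sigma_2)\theta}.
\]
Since $x\cot x$ decreases on $(0,\pi)$, the product $ab$ increases from $\sigma_1\sigma_2/((1+\sigma_1)(1+\sigma_2))$ to $\infty$.
By~\eqref{eq:liquid_sigma} there is a unique $\theta$ with $ab=t$.
We set $\kappa(\sigma)=\pi/\theta-1$.
It is continuous in $\sigma$ and exceeds $\sigma_1$ and $\sigma_2$.

\begin{prop}
\label{prop:canonical}
For every liquid $\sigma$ there is a random stack, taken up to an additive constant, with the following properties.
It is invariant under translations of $\ZZ^3$ and reversible in every box.
Its rows have law $\loz^\circ$ with parameters $\sigma_1$ and $\kappa(\sigma)$, and almost surely
\begin{equation}
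\label{eq:canonical_slope}
y_k(p)-y_0(0)=\sigma\cdot p+\kappa(\sigma)k+o(\abs{k}+\abs{p}).
\end{equation}
Its layer $y_0$ is Gibbs for the five-vertex model.
\end{prop}

We call this the \defn{canonical stack}, and we write $Q_\sigma$ for the law of its layer $y_0$.

\begin{proof}
We start with $n$ fermions on a ring of $M$ sites, that is, with weakly increasing sequences satisfying $y_{k+n}=y_k+M-n$.
Let $\abs{y}$ be the sum over a fixed period.
The transfer matrix with entries $a^{\abs{y'}-\abs{y}}$ for $y\prec y'$ is the half-vertex operator on the ring.
It is diagonalized by Slater determinants of plane waves, and for every $a>0$ the ground state
\[
\Delta(y)=\prod_{1\leq k<l\leq n}\sin\frac{\pi(y_l+l-y_k-k)}{M}
\]
is a positive eigenvector of it and of its transpose.

Consider a path in $\ZZ^2$ with steps $e_1$ and $-e_2$.
Give the sequences along it the weight $\Delta(\text{first})\Delta(\text{last})$, times $a^{\abs{y(p+e_1)}-\abs{y(p)}}$ for each horizontal edge and $b^{\abs{y(p+e_2)}-\abs{y(p)}}$ for each vertical edge.
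This is a stationary Markov chain.
Multiply~\eqref{eq:balance} over a period of $k$, and use $ab=t$ and $\max+\min=\text{sum}$.
This shows that replacing $y(p)$ by $y(p+\one)$ with the forward rule sends the law on one path to the law on the other, and that the backward rule is the reversed kernel.
Hence these laws extend to a translation-invariant reversible stack.

Let $M\to\infty$ with $n/M\to\theta/\pi$.
All increments are tight, because $\EE(y_{k+1}-y_k)=M/n-1$, so there is a subsequential limit.
It is translation invariant and reversible.
By Wick's theorem the particles in a row are determinantal, and their kernel tends to the incomplete beta kernel~\cite{OR03}.
This is the lozenge measure whose three densities are the angles, divided by $\pi$, of the triangle with vertices $0$, $1$, $a\exp(\sqrt{-1}\,\theta)$.
The angles at $0$ and $1$ are $\theta$ and $\sigma_1\theta$, so the rows have law $\loz^\circ$.
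The columns behave in the same way with $b$ and $\sigma_2$.
The ergodic theorem and monotonicity now give~\eqref{eq:canonical_slope}.

It suffices to check the Gibbs property on a large ring.
On $[0,m]^2$ the stack has weight
\[
\Delta(y(0,m))\,\Delta(y(m,0))\,a^{\abs{y(m,0)}}\,b^{\abs{y(0,m)}}\,t^{-\abs{y(0,0)}}\prod\fwd.
\]
Apply~\eqref{eq:balance} between the layers $k$ and $k+1$ for $0\leq k\leq2m$.
This produces the factor $t^{c(y_0)}$ and turns these kernels into backward kernels for the layers above $0$.
By~\eqref{eq:corners} it also cancels $t^{-y_k(0,0)}$ for $0<k\leq2m$.
Now vary $y_0$ in the interior of the square.
Sum over all sites that depend on these values through the backward kernels above and the forward kernels below.
They lie in the layers $0<\abs{k}\leq2m$, since time changes at each step, and they occur only in the kernels.
The sum is therefore $1$, which leaves $t^{c(y_0)}$.
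\end{proof}

\section{Rigidity of reversible stacks}
\label{sec:rigidity}

We now show that the slope of a reversible stack determines its local law.

\begin{thm}[Rigidity]
\label{thm:rigidity}
Let $\sigma$ be liquid.
For each $N$, let $y$ be a stack that is reversible in $\mcB_N$ and satisfies
\begin{equation}
\label{eq:flat}
\max_{\mcB_N}\,\abs{y_k(p)-y_0(0)-\sigma\cdot p-\kappa(\sigma)k}=o(N).
\end{equation}
Then the increments of $y$ near the origin converge in law to those of the canonical stack.
If the stacks are not taken up to a constant, then for every pattern $\xi$ supported on $j\geq0$ we also have
\begin{equation}
\label{eq:independence}
\max_x\PP(y_0(0)=x)\to0,
\qquad
\sum_x\bigl\lvert\PP(\xi,\,y_0(0)=x)-\PP(\xi)\,\PP(y_0(0)=x)\bigr\rvert\to0.
\end{equation}
\end{thm}

The proof needs two lemmas about the row $j=0$.

\begin{lemma}
\label{lemma:uniform}
There is a constant $C$ with the following property.
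If $y$ is reversible in $\mcB_N$ and $n\leq N/C$, then $(y_k(i,0))_{\abs{k},\abs{i}\leq n}$ is uniformly distributed given its values on the boundary of this square.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a path with steps $e_1$ and $-e_2$.
Put $\varepsilon(p)=1$ if both neighbors of $p$ on $\Gamma$ have earlier time (a peak), $\varepsilon(p)=-1$ if both have later time (a valley), and $\varepsilon(p)=0$ otherwise.
Say that $y$ is Gibbs on $\Gamma$ in a window if, given the surrounding values on $\Gamma$, the interlacing arrays in the window have probability proportional to $t^{\sum\varepsilon(p)y_k(p)}$.

First let $\Gamma$ be a staircase, consisting of the points with time $\tau$ or $\tau+1$.
Let $u=y_{k+1}(p)$ lie at a valley, let $w=y_k(p+\one)$, and let $\mcG$ be generated by the other values on $\Gamma$ in $\mcB_{N-2}$.
By (F), the law of $w$ given $u$ and $\mcG$ is $\fwd$.
By (B), the law of $u$ given $w$ and $\mcG$ is $\bwd$.
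So the laws $\pi$ of $u$ and $\pi'$ of $w$ given $\mcG$ satisfy $\pi(u)\fwd(w\mid u)=\pi'(w)\bwd(u\mid w)$.
Comparing with~\eqref{eq:balance}, we get $\pi(u)t^{u-B}=\pi'(w)t^{A-w}$ whenever $\fwd(w\mid u)>0$.
One endpoint $w$ of $[A,B]$ can be reached from every $u$, so $\pi(u)$ is proportional to $t^{-u}$.
Symmetrically, a value $w$ at a peak has conditional law proportional to $t^w$.
Two interlacing arrays that agree outside a window are joined, through their minimum, by changes at single sites of the window.
Hence $y$ is Gibbs on the staircase.

Next, suppose $y$ is Gibbs on $\Gamma$, and replace a valley $p$ by $p+\one$ using noise independent of the values on $\Gamma$.
By~\eqref{eq:balance},
\[
\sum_u t^{-u}\,\fwd(w\mid u)=t^{w}\,t^{-A-B}.
\]
Apart from the two end layers, the product of the factors $t^{-A-B}$ over $k$ lowers $\varepsilon(p+e_1)$ and $\varepsilon(p+e_2)$ by one.
So $y$ is Gibbs on the new path, in a window with a bounded number of layers removed.

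Start from the staircase with peaks at time $-n$.
In order of time, make all the replacements with $p+\one\in\{i\leq n,\,j\leq0\}$.
The noise has the required independence by (F), and there are $O(n)$ rounds.
The final path contains the segment from $(-n,0)$ to $(n,0)$, and $\varepsilon=0$ in its interior.
\end{proof}

Theorem~\ref{thm:aggarwal} describes a tiling near a fixed position.
We need to describe it near a particle with a fixed label, whose position is random.

\begin{lemma}
\label{lemma:tagged}
Let $0<\sigma_1<\kappa$.
Let $(y_k(i))_{\abs{k},\abs{i}\leq N}$ be uniformly distributed among the interlacing arrays with given boundary values, and suppose $\max\abs{y_k(i)-\sigma_1i-\kappa k}=o(N)$.
Then $\max_z\PP(y_0(0)=z)\to0$, and every pattern $\xi$ satisfies
\[
\sum_z\bigl\lvert\PP(\xi,\,y_0(0)=z)-\loz^\circ(\xi)\,\PP(y_0(0)=z)\bigr\rvert\to0.
\]
\end{lemma}

\begin{proof}
The function $H$ is a uniform lozenge height function with fixed boundary values.
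Condition on its values outside a hexagon of side a small multiple of $N$.
Theorem~\ref{thm:aggarwal} then shows that the tiling near $v=(0,z)$ converges to $\loz$, uniformly for $z=o(N)$.

We claim that $\Var H(v)\to\infty$ uniformly for these $v$.
Let $V_m$ be the $\loz$-expectation of the conditional variance of $H(0)$ given the heights outside the ball of radius $m$.
It is the expectation of a local function of the tiling, so $\liminf\Var H(v)\geq V_m$ for every $m$.
By tail triviality and translation invariance, $\Var_{\loz}(H(v')-H(0))\leq4\sup_mV_m$ for every $v'$.
The left side is unbounded, which proves the claim.
The law of $H(v)$ is log-concave by Lemma~\ref{lemma:four_functions}, so its maximum tends to $0$.
Since $\PP(y_0(0)=z)\leq\PP(H(v)=0)$, the first assertion follows.

Let $\zeta$ be a pattern of $H$ in the ball of radius $R$ around $v$.
By Lemma~\ref{lemma:four_functions}, the law of $H(v)$ given $\zeta$ is log-concave and lies stochastically between the laws of $H(v)-2R$ and $H(v)+2R$.
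So Lemma~\ref{lemma:log_concave} gives
\[
\PP(\zeta,\,H(v)=0)=\bigl(\loz(\zeta)+o(1)\bigr)\,\PP(H(v)=0)
\]
whenever $0$ is $\epsilon$-central for $H(v)$.
Now $H(v)\geq0$ if and only if $y_0(0)\leq z$.
Thus the $z$ for which $0$ is $\epsilon$-central are $o(N)$, and they carry all but $2\epsilon+o(1)$ of the law of $y_0(0)$.
The event $y_0(0)=z$ says that $H(v)=0$ and that there is a particle at $v$.
Hence, for these $z$, the tiling near $v$ given $y_0(0)=z$ converges to $\loz$ conditioned on a particle at the center.
Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
By Lemma~\ref{lemma:uniform}, we may condition on the boundary of a square in the row $j=0$ and apply Lemma~\ref{lemma:tagged}.
So this row converges to $\loz^\circ$, and~\eqref{eq:independence} holds for its patterns.

Suppose the same conclusions hold for the rows $0,\dotsc,j$.
In any fixed window, these rows are functions of the values on an earlier staircase and of the noise in the rows up to $j$.
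They are therefore independent of the noise in row $j+1$.
Let $p$ lie in row $j$.
By~\eqref{eq:rule}, $y_k(p+\one)$ is a function of row $j$, of the noise, and of one value in row $j+1$.
That value is $y_k(p+e_2)$ if $t<1$ and $y_{k+1}(p+e_2)$ if $t>1$.
The dependence on it disappears when
\[
G\geq y_{k+1}(p+e_1)-y_k(p+e_1),
\]
because then $G\geq B-A$ and $w=u$.
Follow the chain of dependence to the left.
In the canonical stack the right side of this inequality is stationary along the chain, so the inequality almost surely holds somewhere.
Thus each value in row $j+1$ is, outside an event of arbitrarily small limiting probability, a fixed local function of row $j$ and of independent noise.
The same function works for the canonical stack.
This extends both conclusions to row $j+1$.
Finally, moving the origin by a bounded amount gives convergence of the patterns that meet $j<0$.
\end{proof}

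\section{Uniqueness of Gibbs measures}
\label{sec:results}

Let $\mu_s$ be the measure obtained from $Q_\sigma$ by~\eqref{eq:palm}.

\begin{thm}[Uniqueness]
\label{thm:uniqueness}
For every $r>0$ and $s\in\mcL_r$, the five-vertex model has exactly one ergodic translation-invariant Gibbs measure of slope $s$.
For $r\neq1$ it is $\mu_s$.
\end{thm}

We prove this by making any Gibbs surface the layer $y_0$ of a stack to which Theorem~\ref{thm:rigidity} applies.

\subsection{Lifting for $t>1$}

Here each rule computes a layer locally from the adjacent layer, so translation invariance is not needed.

\begin{prop}
\label{prop:lift_large}
Let $t>1$ and let $\sigma$ be liquid.
Suppose $L$ is Gibbs on $[-N,N]^2$ given its boundary values, and $\max\abs{L(p)-L(0)-\sigma\cdot p}=o(N)$.
Then $L$ is the layer $y_0$ of a stack that is reversible and satisfies~\eqref{eq:flat} in $\mcB_K$, where $K=\lfloor N/10\rfloor$.
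\end{prop}

\begin{proof}
Put $y_0=L$.
With independent noise, define $y_{-1},\dotsc,y_{-K}$ by the forward rule and $y_1,\dotsc,y_K$ by the backward rule.
At each step the domain loses one row and one column, and the new layer interlaces with the old one.

Apply~\eqref{eq:balance} and~\eqref{eq:corners} on $[-5K,5K]^2$ to the layers $0,\dotsc,K$.
As a function of the values in the interior of this square, the joint weight becomes $t^{\bar c(y_K)}$ times the product of the forward kernels of all the lower layers.
Take the sites of $\mcB_K$ with time $\tau$ and $k<K$, together with all sites that depend on them through these kernels.
They lie over $[-3K,3K]^2$ and have time at least $\tau$.
Given all the other values, they are generated by the forward rule.
This proves (F), and (B) is symmetric.

Couple $y$ with the canonical stack so that they agree at the origin and have the same forward noise in the negative layers.
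Their layers $0$ differ by $o(N)$ on $[-N,N]^2$.
The rule is local, monotone, and commutes with constants, so the negative layers also differ by $o(N)$.
The positive layers are treated with the backward noise.
Now~\eqref{eq:flat} follows from~\eqref{eq:canonical_slope}.
\end{proof}

\subsection{Lifting for $t<1$}

In this subsection $t<1$ and $\sigma$ is liquid.
\defn{Stationary} means invariant under translations of $\ZZ^2$, up to an additive constant.
The forward rule is now last-passage percolation below a ceiling, and the next lemma is where~\eqref{eq:liquid_sigma} is used again.

\begin{lemma}
\label{lemma:next_layer}
Let $L$ be a stationary surface of slope $\sigma$, and let $G$ be independent noise.
Then
\begin{equation}
\label{eq:ceiling}
\ell(p)=\min\bigl\{L(p-\one),\ \max\{\ell(p-e_1),\ell(p-e_2)\}+G(p)\bigr\}
\end{equation}
has a largest solution $\ell\colon\ZZ^2\to\ZZ$.
It is jointly stationary with $L$ and has slope $\sigma$.
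The value $\ell(p)$ depends only on $L$ and on the noise at points $p'\leq p$.
Almost surely $\ell(p)=L(p-\one)$ at points of arbitrarily early and arbitrarily late time.
\end{lemma}

\begin{proof}
Set $\ell^n(p)=L(p-\one)$ at times up to $-n$, and use~\eqref{eq:ceiling} afterwards.
These functions decrease with $n$ and dominate every solution.
We must show that their limit is finite.
If $\Pi$ is an infinite up-right path ending at $p$, then induction along $\Pi$ gives
\begin{equation}
\label{eq:path_bound}
\ell^n(p)\geq\inf_{p'\in\Pi}\Bigl(L(p'-\one)+\sum_{p''\in\Pi,\ p''>p'}G(p'')\Bigr).
\end{equation}
The last-passage constant of the noise in direction $v$ is $\bigl(t(v_1+v_2)+2\sqrt{tv_1v_2}\bigr)/(1-t)$~\cite{Joh00}.
Condition~\eqref{eq:liquid_sigma} reads $(\sigma_1-m)(\sigma_2-m)<t/(1-t)^2$ with $m=t/(1-t)$.
It implies that this constant exceeds $\sigma\cdot v$ for some $v$ with positive entries.
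So there is a lattice vector $v$ whose expected last-passage time exceeds $\sigma\cdot v$.
Let $\Pi$ consist of maximizing paths between the successive points $p-nv$.
By the law of large numbers and the slope of $L$, the bracket in~\eqref{eq:path_bound} tends to $+\infty$ along $\Pi$.
Hence $\ell=\lim\ell^n$ is finite.

Stationarity and the dependence on the noise follow from the construction.
The difference $L-\ell$ is stationary and finite, and the increments of $\ell$ are nonnegative.
By the ergodic theorem, $\ell$ has slope $\sigma$.
If $\ell(p)<L(p-\one)$ everywhere, then $\ell+1$ would be a larger solution.
The last claim follows by recurrence.
\end{proof}

Let $\ent(L)$ be the entropy per site of the increments of a stationary surface, and define the \defn{pressure} $\pres(L)=\ent(L)+\log t\cdot\EE\,c_0(L)$.
It is finite when $L$ has a slope.
We include the standard proof that Gibbs measures maximize it.

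\begin{lemma}
\label{lemma:pressure}
Let $L$ and $L'$ be stationary surfaces of slope $\sigma$.
If $L$ is Gibbs, then $\pres(L')\leq\pres(L)$.
\end{lemma}

\begin{proof}
Let $Z$ be the sum of $t^{c(f)}$ over the surfaces $f$ on $[0,n]^2$ that vanish at the origin and stay within $\epsilon n$ of $\sigma\cdot p$.
With probability tending to $1$, both $L-L(0)$ and $L'-L'(0)$ are of this kind.
The increments are integrable, so the exceptional events contribute $o(n^2)$ to entropies and to $\EE\,c$.
Jensen's inequality gives $n^2\pres(L')\leq\log Z+o(n^2)$.

Fix such an $L$.
Let $d(p)$ be the distance to the boundary, let $\gamma=\frac12\min\sigma_i$, and put
\[
U=L\vee\lfloor\sigma\cdot p-\epsilon n+\gamma d(p)\rfloor,
\qquad\qquad
D=L\wedge\lceil\sigma\cdot p+\epsilon n-\gamma d(p)\rceil.
\]
The map $f\mapsto D\vee(f\wedge U)$ produces surfaces with the boundary values of $L$, and it changes $f$ only within $O(\epsilon n)$ of the boundary.
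The increments parallel to the boundary in this strip sum to $O(\epsilon n^2)$.
So the map changes $c$ by $O(\epsilon n^2)$ and is at most $e^{O(\epsilon n^2)}$-to-one.
Hence the partition function with the boundary values of $L$ is at least $Ze^{-O(\epsilon n^2)}$.
The Gibbs property now gives $n^2\pres(L)\geq\log Z-O(\epsilon n^2)-o(n^2)$.
Let $\epsilon\to0$.
\end{proof}

\begin{prop}
\label{prop:lift_small}
A stationary Gibbs surface $L$ of slope $\sigma$ is the layer $y_0$ of a stack that is reversible in every box and satisfies~\eqref{eq:flat}.
\end{prop}

\begin{proof}
Put $y_0=L$.
Define the layers $k<0$ successively by Lemma~\ref{lemma:next_layer}, and the layers $k>0$ by its backward version, all with independent noise.
Every layer has slope $\sigma$.

\emph{Reversibility.}
Let $Y=(y_{-K},\dotsc,y_K)$.
Put $m_k=\EE\,c_0(y_k)$, which equals $\EE\,\bar c_0(y_k)$ by stationarity.
Let $\phi_k=-\EE\log\fwd$ for the step from layer $k+1$ to layer $k$, and let $\beta_{k+1}=-\EE\log\bwd$ for the opposite step.
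These are finite, and~\eqref{eq:balance} gives
\[
\beta_{k+1}=\phi_k+(m_k-m_{k+1})\log t.
\]
Order $\ZZ^2$ by time and then by $i$.
Entropy per site, absolute or relative to another stationary field, is the conditional entropy at one site given the past for this order or for the opposite one~\cite{Con72}.
Reveal the layers in the order of their construction, and condition in addition on the earlier noise.
This gives
\[
\ent(Y)\geq\ent(y_0)+\sum_{k=-K}^{-1}\phi_k+\sum_{k=1}^{K}\beta_k
=\pres(y_0)-m_K\log t+\sum_{k=-K}^{K-1}\phi_k.
\]
By Lemma~\ref{lemma:pressure} we have $\pres(y_0)\geq\pres(y_K)$, so
\begin{equation}
\label{eq:entropy}
\ent(Y)\geq\ent(y_K)+\sum_{k=-K}^{K-1}\phi_k.
\end{equation}

On the other hand, let $\mcG_k$ be generated by all increments of $y_K$, by the increments of the layers of $Y$ in the past of the origin, and by the increments at the origin of the layers between $k$ and $K$.
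Then $\ent(Y)-\ent(y_K)$ is the sum over $k<K$ of the conditional entropies of $y_k(0)-y_k(-e_1)$ given $\mcG_k$.
By the last claim of Lemma~\ref{lemma:next_layer}, the past increments determine the differences between consecutive layers.
So $\mcG_k$ determines the forward parents of $(k,0)$ up to a common constant.
The $k$th conditional entropy is then at most $\phi_k$, with equality only if the conditional law is $\fwd$.
By~\eqref{eq:entropy}, equality holds for every $k$.
Since $K$ is arbitrary, this proves (F), and (B) is symmetric.

\emph{Flatness.}
Let $y^+$ be the canonical stack of slope $\sigma+\eta\one$, which is liquid for small $\eta>0$.
Couple it with $y$ so that the forward noise agrees in the negative layers and $y^+_0(p_0)=y_0(p_0)$ at $p_0=(N,N)$.
Put
\[
S=\sup_{p\leq p_0}\bigl(y^+_0(p)-y_0(p)\bigr).
\]
Comparing slopes and using stationarity, we see that $S$ is finite and tight in $N$.
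We claim that $y_k(p)\geq y^+_k(p)-S$ for all $k\leq0$ and $p\leq p_0$.
In each layer this fails at only finitely many points, again by comparing slopes.
If it fails in some layer $k$, choose a failure of earliest time in the layers from $k$ to $-1$.
The inequality holds at its parents, which contradicts monotonicity of the rule.

The canonical stack of slope $\sigma-\eta\one$ gives the matching upper bound.
Now use~\eqref{eq:canonical_slope} and the continuity of $\kappa$, and let $\eta\to0$.
This gives~\eqref{eq:flat} for $k\leq0$, and $k\geq0$ is symmetric.
\end{proof}

\subsection{Proof of uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
Let $L$ be a stationary Gibbs surface of liquid slope $\sigma$.
If $t<1$, apply Proposition~\ref{prop:lift_small}.
If $t>1$, apply Proposition~\ref{prop:lift_large} on growing squares.
In both cases Theorem~\ref{thm:rigidity} shows that every pattern of $L$ has the probability given by $Q_\sigma$.
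Conversely, $Q_\sigma$ is a stationary Gibbs measure of slope $\sigma$ by Proposition~\ref{prop:canonical}.
So are its ergodic components, and hence it is ergodic.
The Palm correspondence transfers this to height functions.
\end{proof}

\begin{cor}
\label{cor:torus}
For $s\in\mcL_r$, the five-vertex measure on the $N\times N$ torus with height changes $\lfloor Ns_1\rfloor$ and $\lfloor Ns_2\rfloor$ converges to $\mu_s$.
\end{cor}

\begin{proof}
A subsequential limit is a translation-invariant Gibbs measure with mean slope $s$.
The surface tension $\Sigma$ is convex on the triangle and strictly convex on $\mcL_r$~\cite{dGKW21}.
By the variational principle, the pressure of a translation-invariant height function of mean slope $s'$ is at most $-\Sigma(s')$.
Upper semicontinuity of entropy gives equality for the torus limit.
Hence the slope $s'$ of its ergodic components satisfies $\EE s'=s$ and $\EE\,\Sigma(s')\leq\Sigma(s)$.
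Strict convexity forces $s'=s$ almost surely, and Theorem~\ref{thm:uniqueness} applies.
\end{proof}

\section{Local statistics for arbitrary boundary conditions}
\label{sec:local}

In this section $r>1$.
Proposition~\ref{prop:lift_large} and Theorem~\ref{thm:rigidity} already give the local statistics of $L$ at a fixed point $p$.
A fixed vertex of the five-vertex lattice corresponds under~\eqref{eq:shear} to a random $p$, so one more step is needed.

\begin{thm}[Local statistics]
\label{thm:local}
Let $r>1$ and $s\in\mcL_r$.
For each $N$, let $h$ be Gibbs on $[-N,N]^2$ given its boundary values, and suppose $\max\abs{h(q)-s\cdot q}=o(N)$.
Then the configuration near the origin converges in law to $\mu_s$.
\end{thm}

\begin{proof}
On a square of side a small multiple of $N$, the surface $L$ of $h$ is within $o(N)$ of $\sigma\cdot p$.
We condition on its boundary values there, so that Lemma~\ref{lemma:four_functions} applies to $L$.
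Write $Q=Q_\sigma$.

Let $p=o(N)$, and let $\xi$ be a pattern of $L$ around $p$ with $Q(\xi)>0$.
Apply Proposition~\ref{prop:lift_large} and Theorem~\ref{thm:rigidity} at $p$ and at a point $p'$ just below the support of $\xi$.
Then $\PP(\xi)\to Q(\xi)$, the difference $L(p)-L(p')$ is tight, and~\eqref{eq:independence} holds for $L(p')$.
So the largest atom of $L(p)$ tends to $0$, and conditioning on $\xi$ changes its distribution function by $o(1)$.
Both laws are log-concave.
By Lemma~\ref{lemma:log_concave},
\begin{equation}
\label{eq:local_limit}
\PP(\xi,\,L(p)=x')=\bigl(Q(\xi)+o(1)\bigr)\,\PP(L(p)=x),
\end{equation}
uniformly for $x$ that are $\epsilon$-central for $L(p)$ and for bounded $x'-x$.

Now take $p=-x\one$, and put $D=L(p)-L(p-\one)$.
By~\eqref{eq:shear}, $h(0)=x$ if and only if $L(p)=x+y$ for some $0\leq y\leq D$.
Since $D$ is tight and the atoms of $L(p)$ tend to $0$, so do the atoms of $h(0)$.
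Hence the $x$ that are $\epsilon$-central for $h(0)$ carry all but $2\epsilon+o(1)$ of its law.
Such an $x$ is $o(N)$, and it is $\epsilon$-central for $L(p)$ by~\eqref{eq:shear}.
It suffices to prove convergence conditionally on $h(0)=x$ for these $x$.

The configuration of $h$ near the origin is determined by $y$ and by the pattern of $L$ around $p$.
Put $m=1+\sigma_1+\sigma_2$.
By~\eqref{eq:local_limit} and~\eqref{eq:palm}, every local event $E$ satisfies
\[
\PP(E,\,h(0)=x)\geq\bigl(m\,\mu_s(E)-o(1)\bigr)\,\PP(L(p)=x).
\]
It remains to show that $\PP(h(0)=x)\leq(m+o(1))\,\PP(L(p)=x)$.
The terms with $y\leq Y$ obey this bound by~\eqref{eq:local_limit}, since $\sum_{y\geq0}Q(D\geq y)=m$.
For the other terms, apply~\eqref{eq:four_functions} with $n=0$ on $W=\{p,p-\one\}$, with $g'=(x,x)$, and sum over $g$.
This gives
\[
\frac{\PP\bigl(L(p)>x+Y,\ L(p-\one)\leq x\bigr)}{\PP(L(p)=x)}
\leq
\frac{\PP\bigl(L(p)>x+Y,\ L(p-\one)=x\bigr)}{\PP\bigl(L(p)=L(p-\one)=x\bigr)}.
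\]
By~\eqref{eq:local_limit} at $p-\one$, the right side tends to $Q(D>Y)/Q(D=0)$.
Here $Q(D=0)>0$, because in the canonical stack the event $y_0(p-\one)=y_2(p-\one)$ has positive probability and forces $D=0$.
Let $Y\to\infty$.
\end{proof}

For $r>1$, the rescaled height function in a domain with converging boundary values tends in probability to a deterministic limit shape~\cite{dGKW21}.

\begin{cor}
\label{cor:limit_shape}
Let $r>1$, and let $h_n$ be five-vertex height functions on domains of size $n$, with arbitrary boundary conditions and limit shape $\mathfrak{h}$.
Suppose $\mathfrak{h}$ is differentiable at an interior point $z$, with $\nabla\mathfrak{h}(z)=s\in\mcL_r$.
If $q_n/n\to z$, then the configuration near $q_n$ converges in law to $\mu_s$.
\end{cor}

\begin{proof}
Choose $\delta_n\to0$ slowly.
After subtracting a constant, $h_n$ satisfies the hypotheses of Theorem~\ref{thm:local} on the square centered at $q_n$ with $N=\lfloor\delta_nn\rfloor$.
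\end{proof}

\end{document}
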